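\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\geq{\geqslant}
\def\leq{\leqslant}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\I}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Convex hulls which have the same bending}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the hyperbolic convex hulls of closed subsets of the Riemann sphere which are not contained in a circle. We show that a homeomorphism between two such sets which preserves the bending of their convex hulls is a M\"obius transformation, as soon as its graph has zero area. In particular, a non-round quasicircle is determined by its two bending laminations. The uniqueness predicted by Thurston's bending conjecture follows for quasifuchsian groups of any topological type, and for finitely generated Kleinian groups, geometrically finite or not.
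\end{abstract}

\maketitle

Let $\Lambda$ be a closed subset of the sphere at infinity $\Sph$ of $\mathbb H^3$, not contained in a circle. We use the projective model, where $\mathbb H^3$ is the open unit ball of $\mathbb R^3$. The convex hull $C(\Lambda)$ is then a compact convex body, and its boundary $\Sigma(\Lambda)$ is a topological sphere containing $\Lambda$. The surface $\Sigma(\Lambda)-\Lambda$ consists of totally geodesic \emph{faces} and of disjoint complete geodesics, the \emph{bending lines}. The angle by which the support planes turn defines a transverse measure for these lines, and turns them into the \emph{bending measured lamination} of $\Lambda$ \cite{Thu}\cite{EpsMar}.

Thurston conjectured that, when $\Lambda$ is the limit set of a Kleinian group, the bending determines the group among its deformations. Bonahon \cite{Bon} proved this for the quasifuchsian groups of finite type which are close enough to being fuchsian. Uniqueness was also obtained for laminations made of closed curves \cite{BonOta} and for punctured torus groups \cite{Ser2}. Dular and Schlenker proved the conjecture for convex cocompact groups \cite{DulSch1}, and later added infinitesimal rigidity \cite{DulSch2}. Dular extended the uniqueness to one-sided degenerate surface groups \cite{Dul1} and to all geometrically finite groups \cite{Dul2}. The case of a general finitely generated group is left open in \cite{Dul2}. All these proofs take place in a finite-dimensional deformation space.

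We show here that no group is needed. Say that a homeomorphism $\varphi:\Lambda\to\Lambda'$ \emph{preserves the bending} if it extends to an orientation-preserving homeomorphism $\Sigma(\Lambda)\to\Sigma(\Lambda')$ which sends the bending lines of $\Lambda$ exactly onto those of $\Lambda'$, and respects the transverse measures.

\begin{thm}
\label{thm:Main}
Let $\Lambda$ and $\Lambda'$ be closed subsets of $\Sph$, neither of which is contained in a circle, and let $\varphi:\Lambda\to\Lambda'$ be a homeomorphism which preserves the bending. If the graph of $\varphi$ has zero $2$--dimensional Hausdorff measure in $\Sph\times\Sph$, then $\varphi$ is the restriction of a M\"obius transformation.
\end{thm}

The hypothesis on the graph is automatic if $\Lambda$ is countable. It also holds if $\Lambda$ has zero area and $\varphi$ extends quasiconformally to $\Sph$ (Lemma~\ref{lem:Graph}). For finite sets, Theorem~\ref{thm:Main} is Rivin's uniqueness theorem for ideal polyhedra \cite{Riv}; see \cite{GYZ} for results on infinite ideal polyhedra. For quasiconformal maps and sets with no bending line, it is the rigidity of Schottky sets of zero area, due to Bonk, Kleiner and Merenkov \cite{BKM}.

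We give two applications. A \emph{parametrized quasicircle} is the restriction $\xi:\mathbb S^1\to\Sph$ of a quasiconformal homeomorphism of $\Sph$. If its image $\Lambda$ is not a round circle, $\Sigma(\Lambda)-\Lambda$ has one component on the left of $\xi$ and one on its right. Pulling back the endpoints of their bending lines by $\xi$ gives two measured laminations $\beta^+(\xi)$ and $\beta^-(\xi)$ of the hyperbolic plane bounded by $\mathbb S^1$.

\begin{thm}
\label{thm:Quasicircles}
Let $\xi_1$ and $\xi_2$ be parametrized quasicircles whose images are not round circles. If $\beta^+(\xi_1)=\beta^+(\xi_2)$ and $\beta^-(\xi_1)=\beta^-(\xi_2)$, then $\xi_2=h\circ\xi_1$ for some M\"obius transformation $h$.
\end{thm}

This answers the uniqueness part of a question of Schlenker \cite[Question~3.3]{Sch}. It applies to the quasiconformal deformations of any fuchsian group of the first kind, possibly infinitely generated or with torsion.

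Next, let $\Gamma$ be a finitely generated, torsion-free, non-elementary Kleinian group, whose domain of discontinuity $\Omega$ is non-empty. Its marked quasiconformal deformations form a space $\mathcal Q(\Gamma)$, the Teichm\"uller space of the finite type surface $S=\Omega/\Gamma$. Let $\mathcal F(\Gamma)$ be the closed subset where the limit set lies in a circle. For any other deformation, the boundary of the convex core is a marked copy of $S$, and its bending belongs to the space $\mathcal{ML}(S)$ of compactly supported measured laminations.

\begin{thm}
\label{thm:Groups}
For every such $\Gamma$, the bending map $\beta:\mathcal Q(\Gamma)-\mathcal F(\Gamma)\to\mathcal{ML}(S)$ is a homeomorphism onto an open subset.
\end{thm}

Degenerate ends, cusps and compressible boundary are all allowed. When $\Gamma$ is a fuchsian lattice, this is the main theorem of \cite{Bon} with the neighborhood of the fuchsian locus replaced by the whole space, a case already contained in \cite{Dul2}. We use none of the earlier uniqueness theorems.

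Theorem~\ref{thm:Main} is proved in Section~\ref{sect:Rigidity}, and the other two in Section~\ref{sect:Applications}. The idea is to count fixed points. The map $\varphi$ extends to a homeomorphism of the sphere, whose total fixed point index is $2$. Using the equality of the bending measures, we split this index into non-negative local terms. If $\varphi$ is not M\"obius, we can move $\Lambda'$ so as to produce three positive contributions, which is one too many.

This general strategy is that of He and Schramm \cite{HeSch} for circle packings. Mishchenko \cite{Mis} extended it to configurations of overlapping disks in which no three disks meet. The use of the torus $\partial D\times\partial D'$ and the special role of nested disks both appear in his work. Our disks overlap without restriction and come in continuous families, and the main new ingredient is the monotonicity property of Proposition~\ref{prop:Forward}.

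\section{Pairs of marked disks}
\label{sect:Disks}

A \emph{disk} is an open round disk in $\Sph$, with its boundary oriented so that the disk is on the left. In this section, $D$ and $D'$ are disks whose closures do not cover $\Sph$. Unless their boundaries are equal or tangent, they are \emph{apart} (their closures are disjoint), or \emph{nested} (one contains the closure of the other), or they \emph{cross} (their boundaries meet in two points).

Let $\Delta$ be the diagonal of $\Sph\times\Sph$. The \emph{winding number} of a loop $(z,z')$ in $\overline D\times\overline D{}'-\Delta$ is that of $z'-z$ around $0$, in a M\"obius coordinate where both disks are bounded. It does not depend on the coordinate, because the complement of $\overline D\cup\overline D{}'$ is connected.

A \emph{flag} is a pair $x=(D,p)$, with \emph{base point} $p\in\partial D$. For two flags $x=(D,p)$ and $x'=(D',p')$ with $p\neq p'$, set
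$$
\omega(x,x')=\arg\frac{\tau\tau'}{(p'-p)^2},
$$
where $\tau$, $\tau'\in\mathbb C$ are the positive unit tangent vectors to $\partial D$ at $p$ and to $\partial D'$ at $p'$. This angle is M\"obius invariant. The flags are \emph{linked} if $p\in D'$ and $p'\in D$, which forces the disks to cross. They are \emph{aligned} if they are linked and $\omega(x,x')=0$.

\begin{lem}
\label{lem:Torus}
Suppose that $D$ and $D'$ cross. On linked pairs, $\omega$ takes its values in $\left]-\pi,\pi\right[$ and has negative derivatives with respect to $p\in\partial D$ and to $p'\in\partial D'$. The closure of the set of aligned pairs is an arc $K$ in the torus $\partial D\times\partial D'$, joining the two points where this torus meets $\Delta$. The winding number of a loop in $\partial D\times\partial D'-\Delta$ is the number of times it crosses $K$, counted positively when $\omega$ decreases and negatively otherwise.
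\end{lem}

\begin{proof}
Choose a coordinate where $D=\{0<\arg z<\pi\}$ and $D'=\{\alpha-\pi<\arg z<\alpha\}$, with $0<\alpha<\pi$. The linked pairs are given by $p=s$ and $p'=te^{\I\alpha}$ with $s$, $t>0$, and the positive direction of $\partial D'$ is that of decreasing $t$. Then
$$
\omega=\pi+\alpha-2\arg(te^{\I\alpha}-s).
$$
The last argument increases from $\alpha$ to $\pi$ with $s/t$, and $\omega=0$ exactly when $s=t$. This proves the first two statements.

The first homology group of $\partial D\times\partial D'-\Delta$ is generated by three loops: $\{a\}\times\partial D'$ with $a\notin\overline D{}'$, then $\partial D\times\{a'\}$ with $a'\notin\overline D$, and $\{b\}\times\partial D'$ with $b\in D'$. On these, the winding number and the crossing number both take the values $0$, $0$, $1$.
\end{proof}

A \emph{marked disk} is a triple $e=(D;p,q)$, where $p$, $q\in\partial D$ are distinct. Its \emph{front arc} is the positive arc of $\partial D$ from $p$ to $q$, and the other arc is its \emph{back arc}. Its \emph{reverse} is $\bar e=(D;q,p)$. There are two ways to move $e$ forward. A \emph{slide} keeps $D$ fixed and moves $p$ and $q$ monotonically into the front arc, either of them being allowed to stay still. The \emph{rotation} of angle $\theta\geq0$ keeps $p$ and $q$ fixed and replaces $D$ by $e^{-\I\theta}D$, in a coordinate where $p=0$ and $q=\infty$.

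View $\mathbb H^3$ as the set of future unit timelike vectors of the Minkowski space $\mathbb R^{3,1}$, and $\Sph$ as the set of future null rays. Then $D=\{\ell\,;\,\langle n,\ell\rangle>0\}$ for a unique unit spacelike vector $n$. Let $m$ be the vector associated in this way to the disk orthogonal to $D$ which meets $\partial D$ along the front arc. During a rotation,
\begin{equation}
\label{eq:Rotation}
\frac{dn}{d\theta}=m,\qquad \frac{dm}{d\theta}=-n.
\end{equation}
If the front arc is seen under the angle $2\vartheta\in\left]0,2\pi\right[$ from a point $y$ of the hyperbolic plane bounded by $\partial D$, then
\begin{equation}
\label{eq:Cot}
\langle m,y\rangle=-\cot\vartheta .
\end{equation}
Indeed, we can take $y=(0,0,0,1)$, $n=(0,0,1,0)$ and $m=(1,0,0,\cos\vartheta)/\sin\vartheta$.

Consider now a pair $E=(e,e')$ of marked disks with $p\neq p'$ and $q\neq q'$, and set
$$
Q(E)=\langle n',m\rangle-\langle n,m'\rangle .
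$$
By \eqref{eq:Rotation}, \emph{$Q$ is unchanged when $e$ and $e'$ are rotated by the same angle}.

Suppose that $\overline D\subset D'$. Let $y$, $y'$ be the feet of the common perpendicular to the planes bounded by $\partial D$ and $\partial D'$, let $d$ be its length, and let $2\vartheta$, $2\vartheta'$ be the angles of the front arcs seen from $y$ and $y'$ respectively. Since $n'=n\cosh d-y\sinh d$ and $n=n'\cosh d+y'\sinh d$, formula \eqref{eq:Cot} gives
\begin{equation}
\label{eq:Q}
Q(E)=(\cot\vartheta+\cot\vartheta')\sinh d .
\end{equation}
This has the sign of $\pi-\vartheta-\vartheta'$. When $\overline D{}'\subset D$, the same formula holds for $-Q(E)$.

The pair $E$ is \emph{generic} if the two circles are neither equal nor tangent, if $Q(E)\neq0$, and if neither the flags at $p$, $p'$ nor the flags at $q$, $q'$ are aligned. We then choose a path $\sigma(E)$ from $(p,p')$ to $(q,q')$ in $\partial D\times\partial D'-\Delta$, the \emph{connector} of $E$, as follows.
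\begin{itemize}
\item If the disks are apart, it is any path.
\item If they cross, it is any path avoiding $K$.
\item If they are nested, it follows the two front arcs if $\vartheta+\vartheta'<\pi$, and the two back arcs if $\vartheta+\vartheta'>\pi$.
\end{itemize}
Two choices differ by a loop of winding number $0$. The definition is symmetric in $e$ and $e'$, reversing both marked disks reverses the connector, and the connector can be chosen to vary continuously near a generic pair.

Note that, for nested disks, the winding number of a loop in the torus is the degree of its projection to the boundary of the larger disk. Passing from the back arcs to the front arcs therefore adds $1$ to a winding number.

\begin{lem}
\label{lem:Triangle}
\textup{(a)} Let $E$ be generic. The loop which runs monotonically along the two front arcs and returns along $\sigma(E)$ has non-negative winding number.

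\textup{(b)} Let $p_1,p_2,p_3\in\partial D$ and $p_1',p_2',p_3'\in\partial D'$ be positively ordered triples, such that the three pairs $\bigl((D;p_j,p_{j+1}),(D';p_j',p_{j+1}')\bigr)$, $j\in\mathbb Z/3$, are generic. The loop formed by their connectors has non-negative winding number.
\end{lem}

\begin{proof}
If the disks are apart, every winding number is $0$. If they cross, apply Lemma~\ref{lem:Torus}: the first loop can only cross $K$ positively, and the second avoids $K$. If they are nested, the first loop has winding number $0$ or $1$. So does the second, because the three numbers $\vartheta+\vartheta'$ add up to $2\pi$, so that at most one connector follows the back arcs.
\end{proof}

A \emph{forward path} is a path $E_t=(e_t,e_t')$, $t\in[0,1]$, made of finitely many real analytic moves. Each move either slides both marked disks, or rotates both of them by the same angle. We require that $p_t\neq p_t'$ and $q_t\neq q_t'$, and that all the disks be bounded in one M\"obius coordinate. When $E_0$ and $E_1$ are generic, the \emph{index} of the path is the winding number, in this coordinate, of the loop made of $(p_t,p_t')$, then $\sigma(E_1)$, then $(q_t,q_t')$ backwards, then $\sigma(E_0)$ backwards.

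A \emph{passage at $p$} is a closed time interval during which the flags at $p_t$ and $p_t'$ are linked, and at the ends of which $\omega$ takes non-zero values of opposite signs. Passages at $q$ are defined similarly.

\begin{prop}
\label{prop:Forward}
If a forward path with generic ends has $k\geq0$ disjoint passages at $p$ and $l\geq0$ disjoint passages at $q$, its index is at least $k+l$.
\end{prop}

\begin{proof}
Moving all the $e_t'$ by one M\"obius transformation $h$ close to the identity affects neither the index nor the passages. For almost every $h$, the analytic functions $Q$, $\langle n,n'\rangle\pm1$ and $\sin\omega$ (at $p$ and at $q$) are non-zero at the ends of each move, so that $E_t$ is generic for all but finitely many $t$. We can also arrange that the circles are never equal, and never tangent at one of the four marked points, since these conditions have codimension at least $2$.

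For generic $E_t$, consider the index of the restriction of the path to $[0,t]$. It is locally constant and vanishes at $t=0$. We examine its jump at an exceptional time $t_0$. There is none if the disks are apart at that time.

If they cross, Lemma~\ref{lem:Torus} shows that the jump is the signed number of crossings of $K$ by $(p_t,p_t')$, minus the same number for $(q_t,q_t')$. During a rotation, $d\omega/d\theta=-2$ at $p$ and $d\omega/d\theta=2$ at $q$. During a slide, $\omega$ is non-increasing at $p$ and non-decreasing at $q$, as long as the corresponding flags are linked. Every crossing thus contributes $+1$, and each passage contains a crossing.

If the disks are nested, a jump requires $Q$ to change sign, which can only happen during a slide. Then $\vartheta+\vartheta'$ decreases, the connector passes from the back arcs to the front arcs, and the jump is $+1$.

There remains the case of tangent circles, which only occurs during a rotation. By symmetry, we can assume that $D$ and $D'$ are disjoint or that $D\subset D'$. For $t$ near $t_0$, let $\sigma_t$ be a path from $(p_t,p_t')$ to $(q_t,q_t')$ whose second coordinate follows the arc of $\partial D_t'$ that stays away from the point of tangency. It varies continuously and avoids $\Delta$. It is a connector whenever the disks are apart, and also whenever they cross, because $\partial D_t'\cap\overline D_t$ is then close to the point of tangency. In particular there is no jump if $D$ and $D'$ are disjoint at time $t_0$.

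Suppose that $D\subset D'$ at time $t_0$. Then $n'=n-\ell$, where $\ell$ is a future null vector representing the point of tangency. Set $a=\langle m,\ell\rangle$ and $a'=\langle m',\ell\rangle$. At time $t_0$,
$$
Q=-(a+a'),\qquad \frac d{d\theta}\langle n,n'\rangle=a'-a ,
$$
and $a'$ and $a+a'$ are non-zero. At nearby times the disks cross if $\langle n,n'\rangle<1$, and the connector $\sigma_t$ then follows the front arc of $D_t'$ exactly when $a'<0$. They are nested if $\langle n,n'\rangle>1$, and by \eqref{eq:Q} the connector then follows this front arc exactly when $a+a'<0$. A jump is therefore possible in two cases only.
\begin{itemize}
\item If $a+a'<0<a'$, then $a'-a>0$, and the disks go from crossing to nested.
\item If $a'<0<a+a'$, then $a'-a<0$, and they go from nested to crossing.
\end{itemize}
In both cases the back arc is replaced by the front arc. Comparing the connector with $\sigma_t$ on the nested side, we see that the jump is $+1$.
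\end{proof}

\section{Moving along the boundary of the convex hull}
\label{sect:Bands}

Let $\varphi:\Lambda\to\Lambda'$ preserve the bending, and write $\Sigma=\Sigma(\Lambda)$ and $\Sigma'=\Sigma(\Lambda')$. These spheres are oriented by radial projection to $\Sph$ from an interior point. Support planes at points of $\Sigma-\Lambda$ correspond to the disks $D$ which are disjoint from $\Lambda$ and whose \emph{contact set} $\partial D\cap\Lambda$ has at least two points. Such a plane meets $\Sigma$ along the convex hull of the contact set. This is a face if there are at least three contact points, and a bending line otherwise. There are countably many faces.

By adding geodesics in the faces, enlarge the bending lamination to a lamination $\lambda$ of $\Sigma-\Lambda$ whose complementary regions are ideal triangles. The \emph{cells} of $\Sigma$ are the points of $\Lambda$, the closures of the leaves of $\lambda$, and the closures of these triangles. They are euclidean simplices, and a limit of cells is a cell.

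The map $\varphi$ sends the contact set of each face to that of a face, respecting cyclic orders. It consequently carries $\lambda$ to a similar lamination $\lambda'$. Extending $\varphi$ affinely over each cell gives a bijection $F:\Sigma\to\Sigma'$, which is continuous by compactness of the set of cells. It is homotopic along straight segments to the extension of $\varphi$ given by hypothesis. Thus $F$ is an orientation-preserving homeomorphism which respects the cells and the transverse measures.

A \emph{state} is a marked disk $(D;p,q)$ such that $D\cap\Lambda=\varnothing$ and $pq$ is a leaf of $\lambda$. The \emph{front} of this leaf is its right-hand side when it is oriented from $p$ to $q$. The states of a given oriented leaf are obtained from the first of them by rotations, of angles between $0$ and the atomic weight of the leaf. Using the same angles in $\Sigma'$, we associate to each state $e$ a state $e'=(D';\varphi(p),\varphi(q))$ of $\Lambda'$.

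In the universal cover of a component of $\Sigma-\Lambda$, consider the leaves crossed by a compact transverse geodesic arc, oriented so that the arc crosses them from back to front. Their states are totally ordered, first by the position of the leaf and then by rotation. A \emph{band} is a closed interval $[e_0,e_1]$ of such an ordered set. Its \emph{mass} is the bending measure accumulated from $e_0$ to $e_1$, where the two extreme leaves only count for the angle of rotation that the band contains. The correspondence $e\mapsto e'$ preserves bands and their masses.

We use the following classical description; see \cite[Chapters~1 and~3]{EpsMar} and \cite{KulPin}. The support of the bending measure is the union of the bending lines. Each component of $\Sigma-\Lambda$ is a complete hyperbolic surface, and its universal cover is obtained by bending a hyperbolic plane along the lifted measured lamination.

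Explicitly, given a band $[e_0,e_1]$, unbend the universal cover onto the plane of $e_0$. Choose states $e_0=f_0\leq f_1\leq\dots\leq f_N=e_1$, and bend this plane along the leaves of $f_1,\dots,f_N$ only, the $j$--th angle being the mass of $[f_{j-1},f_j]$. This defines a path of marked disks starting at $e_0$, in which slides and rotations alternate. We call it a \emph{polygonal approximation} of the band. As the largest of the angles tends to $0$, the marked disk reached after the $j$--th rotation becomes uniformly close to $f_j$. The isometry which carries an unbent leaf to its actual position is a limit of products of rotations around leaves of the band, of total angle at most the mass.

Since masses are preserved, the approximations of a band and of its image defined by the $f_j$ and the $f_j'$ have the same angles of rotation. This is how forward paths will arise.

Distances in $\Sph$ are measured in $\mathbb R^3$. Say that a band is \emph{$\delta$--thin} if, along every polygonal approximation of any of its sub-bands or of their reverses, the points $p$, $q$ and the disk $D$ move by less than $\delta$. A triangle crossed by such a band has a side shorter than $\delta$.

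A state $e$ is \emph{followed by a triangle} if a triangle adjacent to the front of its leaf lies in the plane of $e$. Otherwise, $e$ is the limit of the other states of a band starting at $e$. Using a short arc transverse to the leaf, we see that every state has a neighborhood, in the space of states, which is an arbitrarily thin band with no repeated state. Two bands starting at the same state agree until one of them ends, unless they leave some triangle through different sides.

In the rest of this section, we assume that the center $o$ of the ball is interior to both $C(\Lambda)$ and $C(\Lambda')$. For a marked disk, set
$$
u=-\langle n,o\rangle,\qquad v=\langle m,o\rangle,\qquad w=u+\I v .
$$
For a state, $u>0$. The circle $\partial D$ has euclidean radius $(1+u^2)^{-1/2}$. If $2\vartheta$ is the angle of the front arc at its euclidean center, \eqref{eq:Cot} gives
$$
v=-\sqrt{1+u^2}\,\cot\vartheta,\qquad |p-q|=\frac2{\sqrt{1+|w|^2}} .
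$$
In particular, $v\leq0$ exactly when the front arc is at most a half-circle. A slide fixes $u$ and decreases $v$, whereas a rotation multiplies $w$ by $e^{\I\theta}$. By polygonal approximation, this has two consequences for a band.
\begin{enumerate}
\item[(i)] As long as $v>0$, the modulus $|w|$ does not increase, and $u$ decreases at the rate $v$ with respect to mass.
\item[(ii)] If $v(e_0)\leq0$ and $[e_0,e_1]$ has mass at most $\pi/4$, then $|w(e_1)|\geq|w(e_0)|/\sqrt2$.
\end{enumerate}
For (ii), observe that the real part of $e^{\I(\pi/4-s)}w$ does not decrease, where $s$ is the mass accumulated from $e_0$.

\begin{lem}
\label{lem:Small}
For every $\eta>0$, the following holds for all sufficiently small $\eps>0$. If $e=(D;p,q)$ is a state with $|p-q|\leq\eps$ and $v(e)\leq0$, the front arc of $e'$ has diameter less than $\eta$.
\end{lem}

\begin{proof}
Suppose that this arc has diameter at least $\eta$. Then $\sqrt{1+u(e')^2}\leq U$, where $U=2/\eta$. For $\eps$ small, its endpoints are less than $\eta$ apart, so that $v(e')>0$. We claim that there is a band $[e',f']$ of mass at most $1/2$ with $|w(f')|\leq3U$.

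If $v(e')\leq2U$, take $f'=e'$. Otherwise, consider a maximal increasing family of bands which start at $e'$ and on which $v\geq2U$. By (i), their masses are at most $1/2$ and their leaves pass within a bounded hyperbolic distance of $o$. The unbent leaves therefore also pass within a bounded distance of $o$, and they converge to a leaf. It follows that the family has a largest element $[e',g']$.

If $g'$ is not followed by a triangle, maximality gives $v(g')=2U$, and we take $f'=g'$. If it is, the other two sides of the triangle provide two states which extend the band. Both have $v<2U$ and the same $u$ as $g'$. Their front arcs make up the front arc of $g'$, which is more than a half-circle. One of them thus has $\vartheta\geq\pi/4$, hence $v\geq-U$, and we take it for $f'$. This proves the claim.

The leaf of $f'$ has euclidean length at least $2/\sqrt{1+9U^2}$. On the other hand, the corresponding band $[e,f]$ of $\Lambda$ has mass at most $1/2<\pi/4$, and (ii) shows that the leaf of $f$ has length at most $\sqrt2\,\eps$. For $\eps$ small, this contradicts the uniform continuity of $\varphi$.
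\end{proof}

\section{Counting fixed points}
\label{sect:Count}

A flag $x=(D,p)$ with $D\cap\Lambda=\varnothing$ and $p\in\Lambda$ is \emph{regular} if the contact set of $D$ either has exactly two points, or contains a neighborhood of $p$ in $\partial D$. It has an image $x'=(D',\varphi(p))$, independent of $\lambda$. In the first case, $D'$ is given by the correspondence between states. In the second, it is the disk of the corresponding face.

\begin{lem}
\label{lem:Family}
Let $x$ be a regular flag. There is a set $J\ni0$, equal to an open interval minus a countable set, and there are regular flags $x(s)=(D_s,p_s)$, $s\in J$, with $x(0)=x$ and with the following properties.

\textup{(a)} For a suitable $\lambda$, they come from states $e(s)=(D_s;p_s,q_s)$ which occur in increasing order in a band, with $e(s)\to e(0)$ and $e(s)'\to e(0)'$ as $s\to0$. One $\lambda$ can serve for finitely many regular flags with distinct base points.

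\textup{(b)} If $h_0$ is a M\"obius transformation such that $x$ and $h_0x'$ are linked, there is $c>0$ such that
$$
\omega\bigl(x(s),hx(s)'\bigr)-\omega\bigl(x(\tilde s),hx(\tilde s)'\bigr)\geq c\,(\tilde s-s)
$$
for all $s<\tilde s$ close to $0$ and all $h$ close to $h_0$.
\end{lem}

\begin{proof}
Suppose that the contact set is $\{p,q\}$, and let $e=(D;p,q)$. Neither $e$ nor $\bar e$ is followed by a triangle, and every non-trivial band starting or ending at $e$ has positive mass. In a thin band around $e$, let $e(s)$ be a state at signed mass $s$ from $e$. We discard the countably many $s$ for which its disk is that of a face. If the band is thin enough, the flags at $p$ remain linked along polygonal approximations. There, $\omega$ decreases at the rate $2$ during rotations and does not increase during slides. This gives (b) with $c=2$.

Suppose now that $p$ is interior to an arc of the contact set. Choose $q$ slightly after $p$ in this arc, and let $p_s$ and $q_s$ move towards each other at unit speed, with $p_0=p$ and $q_0=q$. The geodesics $p_sq_s$ are disjoint, lie in a face and are as close to $p$ as we wish, so we can include them in $\lambda$. Since $\varphi(p_s)$ moves in the positive direction of $\partial D'$, (b) follows from Lemma~\ref{lem:Torus}.
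\end{proof}

\begin{prop}
\label{prop:Count}
Suppose that $\varphi$ preserves the bending and has no fixed point, and that the interiors of $C(\Lambda)$ and $C(\Lambda')$ meet. Then there cannot exist three regular flags $x_1$, $x_2$, $x_3$ with distinct base points such that each $x_j$ is aligned with $x_j'$.
\end{prop}

\begin{proof}
Suppose that they exist. Choose $\lambda$ as in Lemma~\ref{lem:Family}, and let $g_j$ be the state corresponding to $x_j$. We can assume that $o$ is interior to both convex hulls. The disks of all states are then uniformly smaller than hemispheres.

Let $\rho:\Sigma\to\Sph$ and $\rho':\Sigma'\to\Sph$ be the radial projections, and set $\Phi=\rho'\circ F\circ\rho^{-1}$. This is an orientation-preserving homeomorphism of $\Sph$, so its total fixed point index is $2$. If a cell lies in the plane of a state with disk $D$, the graph of $\Phi$ over its projection lies in $\overline D\times\overline D{}'$.

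Choose $\eta>0$ such that $|\varphi(p)-p|>4\eta$ on $\Lambda$. Choose $\eps<\eta$ satisfying Lemma~\ref{lem:Small}, less than the lengths of the leaves of the $g_j$, and such that $|p-q|\leq\eps$ implies $|\varphi(p)-\varphi(q)|<\eta$. On the projection of a cell of diameter at most $\eps$, we then have $|\Phi(z)-z|>2\eta$. Finally, choose $\delta<\eps/3$ so small that the $\delta$--neighborhood of the disk of any state is still smaller than a hemisphere.

\medskip\noindent
\emph{Step 1: cutting into pieces.}
Call a state \emph{long} if its leaf has euclidean length at least $\eps$. The long states form a compact set. Cover it by the interiors of finitely many bands, each containing a long state, which are $\delta$--thin and have $\delta$--thin images. We take this family invariant under reversal. We also arrange that any of its bands which contains some $g_j$ consists of long states and does not have $g_j$ as an end.

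Shorten each band to the interval between its first and last long states. Then cut it at every state which is an end of one of the shortened bands. All the leaves involved have length greater than $\delta$, whereas each triangle crossed has a side shorter than $\delta$. Two of these bands therefore cannot part ways at a triangle. It follows that, after cutting, two bands coincide up to reversal or have at most ends in common.

The \emph{pieces} are of two kinds. First, we keep the bands obtained which are not reduced to one state, taking one from each pair of reverse bands. Second, we take the triangles which have a side of length at least $\eps$ and are not crossed by these bands. There are finitely many such triangles, since each of them follows an end of a shortened band. Each $g_j$ is, up to reversal, an interior state of a piece.

The \emph{outward states} of a band $[e_0,e_1]$ are $\bar e_0$ and $e_1$. Those of a triangle with disk $D$ and positively ordered vertices $p_1,p_2,p_3$ are the $(D;p_j,p_{j+1})$. No two pieces share an outward state. An outward state $e$ is an \emph{exit} if $\bar e$ is not an outward state of any piece.

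We claim that every exit $e=(D;p,q)$ satisfies $|p-q|\leq\eps$ and $v(e)\leq0$. If $e$ is not long, its leaf is a side of a triangular piece, and not the longest one. The opposite angle is acute, and the front arc is less than a half-circle. Suppose that $e$ is long. It is not followed by a triangle, since that triangle would be a piece or would be crossed by a piece starting at $e$. Similarly, it is not a limit of long states lying in front of it. The states just in front of $e$ are therefore not long. This gives $|p-q|=\eps$ by continuity, and $v(e)\leq0$ by (i).

By Lemma~\ref{lem:Small}, the front arcs of $e$ and $e'$ both have diameter less than $\eta$ for every exit $e$.

\medskip\noindent
\emph{Step 2: general position.}
Inside the piece containing $g_j$, Lemma~\ref{lem:Family} provides a sub-band around $g_j$ at the ends of which $\omega$ takes non-zero values of opposite signs. We take it so thin that the corresponding flags remain linked along its polygonal approximations. We also make two such sub-bands disjoint, unless the two states $g_j$ are reverses of each other.

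Now move $\Lambda'$, $\varphi$ and $F$ by a M\"obius transformation $h$, close enough to the identity to preserve these properties and the strict inequalities above. For almost every $h$, the pair $(e,e')$ is generic for each of the finitely many outward states $e$, and $\Phi$ has no fixed point on the projections of their leaves. Indeed, fixing a given point is a condition of codimension $2$ on $h$.

\medskip\noindent
\emph{Step 3: adding up indices.}
Fill each triangle crossed by a band with the segments issuing from the common vertex of the two sides crossed. Together with the leaves, they form a continuous one-parameter family of segments, whose endpoints move in cells of diameter less than $\delta$. In this way, every piece defines a positively oriented $2$--chain in $\Sigma$, which is degenerate for a band with only one leaf.

The boundary of the sum of these chains lies in the union of the cells of diameter at most $\eps$. The sum covers the complement of this union with multiplicity $1$, and this complement accounts for all the fixed points of $\Phi$. Consequently, the winding numbers of the graph of $\Phi$ over the boundaries of the pieces add up to $2$. Each of them is computed in a coordinate where all the disks of the piece and of its image are bounded, which exists by the choice of $\delta$.

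For an outward state $e$, let $\gamma_e$ be the graph of $\Phi$ over the projection of its leaf, a path from $(p,p')$ to $(q,q')$. Let $k(e)$ be the winding number of the loop which follows $\gamma_e$ and returns along $\sigma(e,e')$. For a piece $P$, let $\ind(P)$ be the winding number of its boundary loop after each $\gamma_e$ has been replaced by $\sigma(e,e')$. Since $k(\bar e)=-k(e)$,
\begin{equation}
\label{eq:Sum}
2=\sum_{\text{pieces }P}\ind(P)+\sum_{\text{exits }e}k(e).
\end{equation}

If $e$ is an exit, $\gamma_e$ and the path along the two front arcs both lie in $(\overline D\cap B)\times(\overline D{}'\cap B')$, where $B$ and $B'$ are the $\eta$--neighborhoods of $p$ and $p'$. This set is contractible and avoids $\Delta$. Thus $k(e)\geq0$ by Lemma~\ref{lem:Triangle}(a).

If $P$ is a triangle, $\ind(P)\geq0$ by Lemma~\ref{lem:Triangle}(b).

If $P$ is a band $[e_0,e_1]$, corresponding fine polygonal approximations of $P$ and of its image form a forward path. It starts at $(e_0,e_0')$ and ends close to the generic pair $(e_1,e_1')$. Along this path, as along the sides of $P$, each of the four marked points stays within $\delta$ of its initial position. The index of the path is therefore $\ind(P)$. If the subdivision includes the ends of the sub-bands of Step~2, each $g_j$ which lies in $P$ gives a passage at $p$, and each $g_j$ whose reverse lies in $P$ gives a passage at $q$.

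By Proposition~\ref{prop:Forward}, the right-hand side of \eqref{eq:Sum} is at least $3$, a contradiction.
\end{proof}

\section{Rigidity}
\label{sect:Rigidity}

We now assume all the hypotheses of Theorem~\ref{thm:Main}. They are unaffected when $\varphi$ is composed with M\"obius transformations. Note that $\Lambda$ has zero area, since it is a projection of the graph of $\varphi$.

\begin{lem}
\label{lem:NoFixedPoint}
For almost every M\"obius transformation $h$, the map $h\circ\varphi$ has no fixed point.
\end{lem}

\begin{proof}
Take a coordinate where $\infty\notin\Lambda$, and fix a M\"obius transformation $g$. The numbers $a\in\mathbb C$ for which $g\circ\varphi+a$ has a fixed point form the image of a subset of the graph under the smooth map $(p,p')\mapsto p-g(p')$. This image has zero area, and we conclude by Fubini's theorem.
\end{proof}

\begin{lem}
\label{lem:Dense}
The base points of regular flags are dense in $\Lambda$.
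\end{lem}

\begin{proof}
Since $\Lambda$ has empty interior, each $p\in\Lambda$ is a limit of points of $\Sigma-\Lambda$. These are convex combinations of contact points, so that $p$ is a limit of contact points by strict convexity of the ball. A contact point which is interior to an arc of its contact set is the base point of a regular flag. Any other one is in the closure of the set of endpoints of bending lines. Finally, there are bands of positive mass arbitrarily close to any bending line. Such a band contains states with exactly two contact points, because there are only countably many faces.
\end{proof}

\begin{prop}
\label{prop:Tangent}
Let $x_1$, $x_2$, $x_3$ be regular flags whose base points $p_1$, $p_2$, $p_3$ are distinct and fixed by $\varphi$. Then $x_1$ and $x_1'$ have the same positive unit tangent vector at $p_1$.
\end{prop}

\begin{proof}
The interiors of $C(\Lambda)$ and $C(\Lambda')$ meet. Otherwise, the plane through $p_1$, $p_2$, $p_3$ would separate them. It would then contain two corresponding faces with complementary disks, and $\varphi$ would reverse the cyclic order of their contact sets. We only use M\"obius transformations $h$ so close to the identity that the interiors of $C(\Lambda)$ and $C(h\Lambda')$ still meet.

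In a coordinate where the $p_j$ are finite, parametrize these $h$ by
$$
h(p_j)=p_j+r_je^{\I t_j},\qquad j=1,2,3 .
$$
Let $\tau_j$ and $\tau_j(h)$ be the unit tangent vectors of the flags $x_j$ and $hx_j'$. For $r_j>0$,
$$
\omega(x_j,hx_j')=\arg\bigl(\tau_j\,\tau_j(h)\bigr)-2t_j .
$$
The right-hand side is a smooth function $\omega_j(r,t)$, defined modulo $2\pi$, even where $r_j=0$. At such parameters $h$ does not depend on $t_j$, and $\partial\omega_j/\partial t_j=-2$.

Suppose that $r_j=0$ and $\tau_j(h)\neq\tau_j$, and choose
\begin{equation}
\label{eq:Direction}
t_j=\arg\bigl(\I\tau_j-\I\tau_j(h)\bigr).
\end{equation}
Then $\omega_j=0$, because $(\I\tau-\I\tau')^2=|\tau-\tau'|^2\,\tau\tau'$ for unit complex numbers. Also, $e^{\I t_j}$ has positive scalar product with the inner normal $\I\tau_j$, and negative scalar product with the inner normal $\I\tau_j(h)$. The flags $x_j$ and $hx_j'$ are therefore linked for all nearby parameters with $r_j>0$.

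Assume that $\tau_1(\mathrm{id})\neq\tau_1$. We first construct three aligned pairs. Keeping $r_2=r_3=0$, the above remark and the Implicit Function Theorem give a small $r_1>0$ and a $t_1$ for which $x_1$ and $hx_1'$ are aligned and $\partial\omega_1/\partial t_1\neq0$. Fix this $r_1$, and consider the flags $x_1(s)$ of Lemma~\ref{lem:Family}. For $s$ small, $x_1(s)$ and $hx_1(s)'$ are aligned for some $t_1(s)$ close to $t_1$, and the values $t_1(s)$ are pairwise distinct by Lemma~\ref{lem:Family}(b).

For $j=2$ or $3$, the condition $\tau_j(h)=\tau_j$ prescribes the argument of the multiplier of $h$ at its fixed point $p_j$. It thus confines $h(p_1)$ to a circle through $p_2$ and $p_3$, which meets the circle $|z-p_1|=r_1$ in at most two points. We can consequently choose $s$ so that $\tau_2(h)\neq\tau_2$ and $\tau_3(h)\neq\tau_3$.

Set $y_1=x_1(s)$, $y_2=x_2$ and $y_3=x_3$, and choose $t_2$ and $t_3$ as in \eqref{eq:Direction}. The three functions $\omega(y_1,hy_1')$, $\omega_2$ and $\omega_3$ vanish at this parameter. Their jacobian matrix with respect to $t$ is triangular, with non-zero diagonal. The Implicit Function Theorem now gives a parameter $(r^0,t^0)$ with all $r_j^0>0$, at which each $y_j$ is aligned with $hy_j'$ and the jacobian matrix is still invertible.

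It remains to get rid of fixed points. Apply Lemma~\ref{lem:Family} to the three flags $y_j$. For $s=(s_1,s_2,s_3)\in J_1\times J_2\times J_3$ close to $0$ and for $r$ close to $r^0$, there is a $t(s,r)$ close to $t^0$ at which each $y_j(s_j)$ is aligned with $hy_j(s_j)'$. The functions $\omega\bigl(y_j(s_j),hy_j(s_j)'\bigr)$ are uniformly Lipschitz in $t$. Together with Lemma~\ref{lem:Family}(b), this gives a constant $L$ such that
$$
|s-\tilde s|\leq L\,|t(s,r)-t(\tilde s,r)| .
$$
Since $s$ ranges over a set of positive measure in $\mathbb R^3$, the values $t(s,r)$ for a fixed $r$ do not form a null set. By Lemma~\ref{lem:NoFixedPoint} and Fubini's theorem, we can therefore choose $r$, and then $s$, so that the corresponding map $h\circ\varphi$ has no fixed point. This contradicts Proposition~\ref{prop:Count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Fix a regular flag $x_1$. Normalize $\Lambda$ and $\Lambda'$ so that $x_1$ and $x_1'$ are both based at $\infty$, with the same tangent direction. Let $X\subset\mathbb C$ be the set of the other base points of regular flags.

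For distinct $y$, $z\in X$, let $h(\zeta)=a\zeta+b$ be such that $h\circ\varphi$ fixes $y$ and $z$. By Proposition~\ref{prop:Tangent}, $h$ preserves the tangent directions at $\infty$, so that $a>0$. In other words, the ratio $\bigl(\varphi(y)-\varphi(z)\bigr)/(y-z)$ is always real and positive. For three non-collinear points of $X$, the three ratios are then equal, since triangles with parallel sides are similar.

By Lemma~\ref{lem:Dense}, $X$ is not contained in a line. After composing $\varphi$ with a homothety and a translation, we can thus assume that it fixes three non-collinear points of $X$. Any other point of $X$ forms a non-degenerate triangle with two of these, and is fixed as well. By density, $\varphi$ is the identity.
\end{proof}

\section{Quasicircles and Kleinian groups}
\label{sect:Applications}

\begin{lem}
\label{lem:Graph}
If $\varphi$ is a quasiconformal homeomorphism of $\Sph$ and $\Lambda$ is a closed set of zero area, the graph of $\varphi_{|\Lambda}$ has zero $2$--dimensional Hausdorff measure.
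\end{lem}

\begin{proof}
Assume that $\varphi(\infty)=\infty\notin\Lambda$. We use two standard properties of quasiconformal maps: $\varphi(\Lambda)$ has zero area, and there is a constant $c$ such that $(\operatorname{diam}\varphi(R))^2\leq c\operatorname{area}\varphi(R)$ for every square $R$. Cover the graph by the sets $R\times\varphi(R)$, where $R$ ranges over those squares of a fine grid which meet $\Lambda$. The sum of the squares of their diameters is at most a constant times the total area of the $R$ and the $\varphi(R)$. This tends to $0$ with the mesh of the grid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Quasicircles}]
The image of $\xi_j$ cuts the boundary of its convex hull into two closed topological disks $\Sigma_j^\pm$. Decompose them into cells as in Section~\ref{sect:Bands}, and extend $\xi_j^{-1}$ affinely over each cell. The resulting map from $\Sigma_j^\pm$ to the closed unit disk is continuous. It is injective, because two leaves of $\Sigma_j^\pm$ cannot have interlaced endpoints. Being a homeomorphism between the boundaries, it is a homeomorphism.

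In particular, the faces of $\Sigma_j^\pm$ correspond to the complementary regions of $\beta^\pm(\xi_j)$, and we can subdivide them in the same way for $j=1$ and $j=2$. Composing the homeomorphisms then shows that $\xi_2\circ\xi_1^{-1}$ preserves the bending. Quasicircles have zero area, so Lemma~\ref{lem:Graph} and Theorem~\ref{thm:Main} apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Groups}]
The map $\beta$ is continuous by \cite{KeeSer}; see \cite[\S2.3]{Ser1} for families with several parameters. Since $\mathcal Q(\Gamma)$ and $\mathcal{ML}(S)$ are manifolds of the same dimension, it suffices by Invariance of Domain to prove that $\beta$ is injective.

Consider two points with the same image. Changing the base point, we can assume that the first is $\Gamma$ itself, and that the second is given by a quasiconformal map $\varphi$ conjugating $\Gamma$ to $\Gamma'$. Let $\Lambda$ and $\Lambda'$ be the limit sets. The limit set of a finitely generated Kleinian group with $\Omega\neq\varnothing$ has zero area, by \cite{Can} and the Tameness Theorem \cite{Ago}\cite{CalGab}. Thus Lemma~\ref{lem:Graph} applies.

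Through the nearest point retractions, $\varphi$ determines a homotopy class of orientation-preserving homeomorphisms $(\Sigma-\Lambda)/\Gamma\to(\Sigma'-\Lambda')/\Gamma'$. By hypothesis, one of them sends the first bending measured lamination to the second. We can also require that it match horocyclic neighborhoods of the cusps, disjoint from these laminations. Lift it to an equivariant homeomorphism $G:\Sigma-\Lambda\to\Sigma'-\Lambda'$, and extend $G$ by $\varphi$ on $\Lambda$.

To check that $G$ is continuous, let $z_k\in\Sigma-\Lambda$ converge to $p\in\Lambda$. If the $z_k$ project outside of the cusp neighborhoods, they are at bounded distance from points $g_k(o)$ with $g_k\in\Gamma$. Then $G(z_k)$ is at bounded distance from $(\varphi g_k\varphi^{-1})(o)$, which converges to $\varphi(p)$.

Otherwise, we can assume that $z_k$ lies in a totally geodesic horodisk $H_k$ covering a cusp neighborhood, and that the $H_k$ are all equal or all distinct. If they are equal, $p$ is their center and $G(z_k)$ converges to the center $\varphi(p)$ of $G(H_k)$. If they are distinct, they leave every compact subset of $\mathbb H^3$ and shrink to $p$. By the first case $G(\partial H_k)$ shrinks to $\varphi(p)$, and so does its convex hull $G(H_k)$.

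Therefore $\varphi_{|\Lambda}$ preserves the bending. By Theorem~\ref{thm:Main}, we can normalize it to be the identity, so that $\Gamma'=\Gamma$. Then $G$ sends each face and each bending line to itself, and is equivariantly homotopic to the identity along geodesics. The homeomorphism of $S$ induced by $\varphi$ is consequently homotopic to the identity, and the two points of $\mathcal Q(\Gamma)$ coincide.
\end{proof}

\medskip
Three comments are in order.

By the Ending Lamination Theorem \cite{BCM}, the marked topological type, the cusps and the ending laminations of $\mathbb H^3/\Gamma$ determine $\Gamma$ up to quasiconformal deformation. Theorem~\ref{thm:Groups} thus says that, in the classification of the hyperbolic $3$--manifolds with finitely generated fundamental group and $3$--dimensional convex core, the conformal boundary can be replaced by the bending measured lamination.

The hypothesis on the graph cannot be removed from Theorem~\ref{thm:Main}, even for quasiconformal maps. Indeed, a Schottky set, namely the complement of a union of at least three disjoint disks, has no bending line. If it has positive area, it admits quasiconformal maps onto other Schottky sets which are not M\"obius on it \cite{BKM}.

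Finally, the argument says nothing about infinitesimal rigidity or about existence. The measured laminations which occur are described in \cite{BonOta}\cite{Lec} for geometrically finite groups, and in \cite{BabOhs} for surface groups. We leave open the existence part of the question of \cite{Sch}.

\begin{thebibliography}{BKM}

\bibitem[Ag]{Ago} Ian Agol, \emph{Tameness of hyperbolic $3$--manifolds}, arXiv:math/0405568.

\bibitem[BaO]{BabOhs} Shinpei Baba, Ken'ichi Ohshika, \emph{Realisation of bending measured laminations by Kleinian surface groups}, arXiv:2106.11564.

\bibitem[Bo]{Bon} Francis Bonahon, \emph{Kleinian groups which are almost fuchsian}, J. Reine Angew. Math. \textbf{587} (2005), pp.~1--15.

\bibitem[BoO]{BonOta} Francis Bonahon, Jean-Pierre Otal, \emph{Laminations mesur\'ees de plissage des vari\'et\'es hyperboliques de dimension $3$}, Ann. of Math. \textbf{160} (2004), pp.~1013--1055.

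\bibitem[BKM]{BKM} Mario Bonk, Bruce Kleiner, Sergei Merenkov, \emph{Rigidity of Schottky sets}, Amer. J. Math. \textbf{131} (2009), pp.~409--443.

\bibitem[BCM]{BCM} Jeffrey F. Brock, Richard D. Canary, Yair N. Minsky, \emph{The classification of Kleinian surface groups, II: The Ending Lamination Conjecture}, Ann. of Math. \textbf{176} (2012), pp.~1--149.

\bibitem[CaG]{CalGab} Danny Calegari, David Gabai, \emph{Shrinkwrapping and the taming of hyperbolic $3$--manifolds}, J. Amer. Math. Soc. \textbf{19} (2006), pp.~385--446.

\bibitem[Ca]{Can} Richard D. Canary, \emph{Ends of hyperbolic $3$--manifolds}, J. Amer. Math. Soc. \textbf{6} (1993), pp.~1--35.

\bibitem[Du1]{Dul1} Bruno Dular, \emph{Bending parameterization of one-sided degenerate Kleinian surface groups}, arXiv:2504.19891.

\bibitem[Du2]{Dul2} \bysame, \emph{Bending parameterization of geometrically finite hyperbolic manifolds}, arXiv:2609.29450.

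\bibitem[DS1]{DulSch1} Bruno Dular, Jean-Marc Schlenker, \emph{Convex co-compact hyperbolic manifolds are determined by their pleating lamination}, arXiv:2403.10090.

\bibitem[DS2]{DulSch2} \bysame, \emph{Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core}, arXiv:2612.00396.

\bibitem[EpM]{EpsMar} David B. A. Epstein, Albert Marden, \emph{Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, in: \emph{Analytical and geometric aspects of hyperbolic space}, L.M.S. Lecture Note Series \textbf{111}, Cambridge University Press, 1987, pp.~113--253.

\bibitem[GYZ]{GYZ} Huabin Ge, Hao Yu, Puchun Zhou, \emph{Infinite ideal polyhedra in hyperbolic $3$--space: existence and rigidity}, arXiv:2506.19528.

\bibitem[HeS]{HeSch} Zheng-Xu He, Oded Schramm, \emph{Fixed points, Koebe uniformization and circle packings}, Ann. of Math. \textbf{137} (1993), pp.~369--406.

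\bibitem[KeS]{KeeSer} Linda Keen, Caroline Series, \emph{Continuity of convex hull boundaries}, Pacific J. Math. \textbf{168} (1995), pp.~183--206.

\bibitem[KuP]{KulPin} Ravi S. Kulkarni, Ulrich Pinkall, \emph{A canonical metric for M\"obius structures and its applications}, Math. Z. \textbf{216} (1994), pp.~89--129.

\bibitem[Le]{Lec} Cyril Lecuire, \emph{Plissage des vari\'et\'es hyperboliques de dimension $3$}, Invent. Math. \textbf{164} (2006), pp.~85--141.

\bibitem[Mi]{Mis} Andrey M. Mishchenko, \emph{Rigidity of thin disk configurations, via fixed-point index}, arXiv:1302.2380.

\bibitem[Ri]{Riv} Igor Rivin, \emph{A characterization of ideal polyhedra in hyperbolic $3$--space}, Ann. of Math. \textbf{143} (1996), pp.~51--70.

\bibitem[Sc]{Sch} Jean-Marc Schlenker, \emph{On the Weyl problem for complete surfaces in the hyperbolic and anti-de Sitter spaces}, arXiv:2012.14754.

\bibitem[Se1]{Ser1} Caroline Series, \emph{Limits of quasifuchsian groups with small bending}, arXiv:math/0209190.

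\bibitem[Se2]{Ser2} \bysame, \emph{Thurston's bending measure conjecture for once punctured torus groups}, arXiv:math/0406056.

\bibitem[Th]{Thu} William P. Thurston, \emph{The geometry and topology of three-manifolds}, Lecture notes, Princeton University, 1976--79.

\end{thebibliography}
\end{document}
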